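\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\HFD}{H_{\mathrm{FD}}}
\newcommand{\HT}{H_{\mathrm{T}}}
\newcommand{\Hb}{\overline{H}{}^1}
\DeclareMathOperator{\esc}{esc}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\supp}{supp}

\title{Shalom's property $\HFD$, recurrence and capacity}
\author{Claude}
\date{Autonomous unpublished manuscript}

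\begin{document}
\maketitle

\begin{abstract}
We prove Shalom's property $\HFD$ for all finitely generated locally-normally-finite-by-$\Z^2$ groups, and in particular for the lamplighter group $(\Z/2\Z)\wr\Z^2$. We determine which wreath products with infinite base have $\HFD$. For semidirect products of a locally normally finite group with an arbitrary group, we give a necessary and sufficient condition in terms of capacity. We also exhibit a finitely presented metabelian group which has $\HFD$ and is not Liouville. This settles two problems stated by Brieussel and Zheng.
\end{abstract}

\section{Introduction}

Following Shalom \cite{Shalom}, a finitely generated group $G$ is said to have property $\HFD$ when the reduced cohomology $\Hb(G,\pi)$ vanishes for all weakly mixing unitary representations $\pi$, that is, those without non-zero finite dimensional subrepresentation. It has the stronger property $\HT$ when $\Hb(G,\pi)$ vanishes for all $\pi$ without non-zero invariant vector. Among amenable groups, $\HFD$ is preserved by quasi-isometries \cite{Shalom}. It is also the basis of Ozawa's proof of the polynomial growth theorem \cite{Ozawa}.

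Shalom established $\HT$ for $F\wr\Z$ with $F$ finite. Brieussel and Zheng \cite[Theorem 1.1]{BZ} extended this to all finitely generated extensions $1\to L\to G\to\Z\to1$ in which $L$ is \emph{locally normally finite}, that is, a union of finite normal subgroups. They also showed that $\HFD$ fails for $(\Z/2\Z)\wr\Z^d$ when $d\ge3$, and left two problems open.
\begin{enumerate}
\item Does $(\Z/2\Z)\wr\Z^2$ have $\HFD$?
\item Can an amenable group have $\HFD$ without being Liouville?
\end{enumerate}
Other sources of groups with $\HFD$ are FC-central extensions (Gournay \cite{Gournay}), cautious random walks (Erschler--Ozawa \cite{EO}), controlled F{\o}lner pairs (Erschler--Zheng \cite{EZ}), and amenable groups of finite Assouad--Nagata dimension (Erschler--Mitrofanov \cite{EM}). The last paper records the first problem as still open.

We answer both questions positively. The first answer is part of the following extension of the theorem of Brieussel and Zheng. We write $\pi^L$ for the subrepresentation on $L$-invariant vectors.

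\begin{theorem}\label{main}
Consider an exact sequence
\[
1\to L\to G\to Q\to1
\]
with $G$ finitely generated and $Q$ virtually $\Z^d$, $d\le2$. Assume that $L$ is locally normally finite or, more generally, that each non-trivial quotient of $L$ has a non-trivial normal subgroup with Kazhdan's property (T). Then the inflation map $\Hb(Q,\pi^L)\to\Hb(G,\pi)$ is an isomorphism for every unitary representation $\pi$. In particular $G$ has $\HFD$, and it has $\HT$ if $Q$ is abelian.
\end{theorem}

The range of quotients is optimal. Any other finitely generated $Q$ is transient by Varopoulos' theorem (see \cite[Theorem 3.24]{Woess}), and then $(\Z/2\Z)\wr Q$ fails $\HFD$ by \cite[Proposition 4.1]{BZ}. The extension need not split, and the hypothesis on $L$ also covers all nilpotent torsion groups. It cannot be replaced by local finiteness, even for $Q=\Z$, see \cite[Section 4.2]{BZ}.

For wreath products we obtain a complete answer, with no amenability assumption.

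\begin{corollary}\label{wreath}
Let $H$ and $Q$ be finitely generated, with $H$ non-trivial and $Q$ infinite. Then $H\wr Q$ has $\HFD$ if and only if $H$ has property (T) and $Q$ is virtually $\Z$ or $\Z^2$. For $F$ finite, $F\wr\Z^2$ has $\HT$.
\end{corollary}

The second problem is solved by some of Baumslag's finitely presented metabelian groups \cite{Baumslag}. Set
\[
B_d=A_d\rtimes\Z^{2d},\qquad A_d=\mathbb{F}_2\bigl[t_k^{\pm1},(1+t_k)^{-1}:1\le k\le d\bigr],
\]
where the basis vectors of $\Z^{2d}$ act by multiplication by the $t_k$ and the $1+t_k$. For $d\ge3$, every symmetric measure with finite generating support on $B_d$ admits non-constant bounded harmonic functions, see Erschler \cite{Erschler} and Erschler--Frisch \cite[Corollary D]{EF}.

\begin{theorem}\label{baumslag}
The group $B_d$ has $\HT$ for $d\le4$, and does not have $\HFD$ for $d\ge5$. Thus $B_3$ and $B_4$ are finitely presented, amenable, non-Liouville groups with $\HFD$.
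\end{theorem}

Both theorems reflect the same phenomenon: what matters is the recurrence of certain subsets of $Q$. Let $F$ be a normal subgroup of $L$ with property (T), for instance a finite one. The conjugate $gFg^{-1}$ only depends on the image $x$ of $g$ in $Q$, and we denote it by $F^x$. Call a non-empty set $S\subset Q$ a \emph{support} if
\[
F^x\not\subset K_S:=\langle F^y:y\notin S\rangle\qquad\text{for all }x\in S.
\]
The space $\cS\subset2^Q$ of supports is invariant under left translations. Fix a symmetric random walk $(\bar Z_n)$ on $Q$, started at $e$, whose step distribution has finite generating support. For a measure $m$ on $\cS$, put
\[
\esc(S)=\one_{\{e\in S\}}\,\PP(\bar Z_n\notin S\text{ for all }n\ge1),\qquad \capa(m)=\int_{\cS}\esc\,dm .
\]
If $m=\sum_{x\in Q}\delta_{xS}$ with $S$ finite, then $\capa(m)$ is the usual capacity of $S$.

\begin{theorem}\label{criterion}
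Let $G=L\rtimes Q$ be finitely generated, and let $F$ be a normal subgroup of $L$ with property (T) whose conjugates generate $L$. Then $G$ has $\HFD$ if and only if $Q$ has $\HFD$ and no $\sigma$-finite $Q$-invariant Borel measure $m$ on $\cS$ satisfies $0<\capa(m)<\infty$.
\end{theorem}

This applies to every finitely generated semidirect product with $L$ locally normally finite: take for $F$ a finite normal subgroup containing the $L$-coordinates of the generators. For non-split extensions with transient quotient we only obtain a sufficient condition, Corollary \ref{vanish}.

In $B_d$ the thinnest supports look like products of $d$ Sierpi\'nski triangles. The threshold in Theorem \ref{baumslag} comes from comparing their dimension $d\log_23$ with $2d-2$.

The proof in \cite{BZ} combines a coupling from \cite{BDCKY} with a sublinear bound on the cocycle. In the plane, sublinear growth is not enough, because $(\Z/2\Z)\wr\Z^2$ carries non-constant harmonic functions of logarithmic growth \cite{BDCKY}. We use instead a martingale in the Hilbert space of the representation, which is bounded in $L^2$ by time reversal. For bounded harmonic functions, Gournay \cite{Gournay26} recently obtained a factorization theorem from the recurrence of centralizers. His hypothesis is not sufficient for cocycles, as it holds for $\mathrm{Sym}(\Z)\rtimes\Z$, which fails $\HFD$ by \cite{BZ}.

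Section \ref{sec:setting} contains the preliminaries. Section \ref{sec:vanish} proves Theorem \ref{main} and the positive half of Theorem \ref{baumslag}. In Section \ref{sec:without} we build cocycles from invariant measures, and deduce Corollary \ref{wreath} and the negative half of Theorem \ref{baumslag}. The proof of Theorem \ref{criterion} is completed in Section \ref{sec:criterion}.

\section{Harmonic cocycles and supports}\label{sec:setting}

Let $\pi$ be a unitary representation of a finitely generated group $G$ on $\HH$. A cocycle is a map $b:G\to\HH$ with $b(gg')=b(g)+\pi_gb(g')$. It defines an affine action $g\cdot w=\pi_gw+b(g)$. Coboundaries are written $\partial w(g)=\pi_gw-w$, and $\Hb(G,\pi)$ is the space of cocycles modulo pointwise limits of coboundaries. Since the values of a cocycle span a separable invariant subspace, we take all Hilbert spaces separable. If $b$ vanishes on a normal subgroup $K$, then $\pi_kb(g)=b(kg)=b(g)$ for $k\in K$, so $b$ is a cocycle of $G/K$ with values in $\HH^K$.

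We use the following standard facts on a discrete group $F$ with property (T), see \cite{BHV}. It is finitely generated, and its affine isometric actions on Hilbert spaces have fixed points. In a unitary representation, the distance from $w$ to the invariant vectors is at most $C\max_f\|\pi_fw-w\|$, where $f$ runs over a finite generating set. Moreover, property (T) passes to quotients and extensions.

\medskip
\emph{Standing notation.} We fix a surjection $\phi:G\to Q$ with kernel $L$, and a normal subgroup $F$ of $L$ with property (T). Let $N$ be the normal closure of $F$ in $G$. Let $\mu$ be a finitely supported symmetric probability measure on $G$ such that $F\cup\supp\mu$ generates $G$. The $\mu$-random walk is $Z_n=X_1\cdots X_n$, and $\bar Z_n=\phi(Z_n)$. We write $b(\mu)=\sum_s\mu(s)b(s)$ and $\pi_\mu=\sum_s\mu(s)\pi_s$. Finally, $p_x$ is the orthogonal projection onto the $F^x$-invariant vectors, $q_x=1-p_x$, $p=p_e$ and $q=q_e$.

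\begin{definition}
A cocycle $b$ is \emph{harmonic} if $b(\mu)=0$. It is \emph{relatively harmonic} if $b|_F=0$ and $p\,b(\mu)=0$.
\end{definition}

The next lemma is a variant of Guichardet's description of $\Hb$ by harmonic cocycles \cite{Guichardet}, which is the case $F=\{e\}$.

\begin{lemma}\label{rep}
Each class in $\Hb(G,\pi)$ contains exactly one relatively harmonic cocycle.
\end{lemma}

\begin{proof}
The cocycles vanishing on $F$ form a Hilbert space $Z^1_F$ for
\[
\langle b,b'\rangle=\tfrac12\sum_s\mu(s)\langle b(s),b'(s)\rangle,
\]
and its topology is that of pointwise convergence. Every class meets $Z_F^1$ by the fixed point property of $F$. If $\partial w_n\to b\in Z^1_F$, then $qw_n\to0$ by property (T), so $\partial(pw_n)\to b$. Hence $\Hb(G,\pi)=Z^1_F/\overline{\partial(p\HH)}$. From $\pi_s^{-1}b(s)=-b(s^{-1})$ we see that the adjoint of $\partial:p\HH\to Z^1_F$ is
\begin{equation}\label{adjoint}
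\partial^*b=-p\,b(\mu).
\end{equation}
So the orthogonal complement of $\partial(p\HH)$ consists of the relatively harmonic cocycles.
\end{proof}

As $F^x$ is normal in $L$, the projection $p_x$ commutes with $\pi(L)$. It also lies in the von Neumann algebra generated by $\pi(L)$. Therefore \emph{the projections $p_x$ commute with each other}. Let $\Lambda$ be their joint spectral measure on $2^Q$, normalized by $\Lambda\{S:x\in S\}=q_x$. It satisfies
\[
\pi_g\Lambda(B)\pi_g^{-1}=\Lambda(\phi(g)B),
\]
and $\Lambda\{\emptyset\}$ is the projection onto $\HH^N$.

Since $F$ is finitely generated, a non-empty set $S$ fails to be a support exactly when $F^x\subset\langle F^y:y\in A\rangle$ for some $x\in S$ and some finite $A$ disjoint from $S$. Such an inclusion forces $q_x\prod_{y\in A}p_y=0$, and there are countably many pairs $(x,A)$. Thus $\cS\cup\{\emptyset\}$ is closed in $2^Q$ and carries $\Lambda$.

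\begin{lemma}\label{pair}
If $b|_F=0$, then $q_{\phi(g)}q_{\phi(g')}\bigl(b(g)-b(g')\bigr)=0$ for all $g,g'\in G$.
\end{lemma}

\begin{proof}
Put $x=\phi(g)$ and $x'=\phi(g')$. The group $F^xF^{x'}$ has property (T), so it fixes a point $w$ in the affine action. The point $b(g)=g\cdot0$ is also fixed by $F^x$, whence $q_x(b(g)-w)=0$. Likewise $q_{x'}(b(g')-w)=0$. The claim follows because $q_x$ and $q_{x'}$ commute.
\end{proof}

We end with some notation on $\cS$. Let $U=\{S\in\cS:e\in S\}$ and
\[
h(S)=\PP(\bar Z_n\notin S\text{ for all }n\ge0),\qquad Pf(S)=\sum_s\mu(s)f(\phi(s)^{-1}S).
\]
Then $h=0$ on $U$, and $h<1$ on $\cS$ by irreducibility. The Markov property gives
\begin{equation}\label{Ph}
Ph-h=\esc .
\end{equation}
Let $\cT$ be the invariant Borel set of all $S\in\cS$ such that $\esc(xS)>0$ for some $x\in Q$.

\section{Vanishing of harmonic cocycles}\label{sec:vanish}

\subsection{Extensions by recurrent groups}

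\begin{proposition}\label{key}
Every relatively harmonic cocycle takes its values in $\HH^N\oplus\Lambda(\cT)\HH$.
\end{proposition}

\begin{proof}
The projection $\Lambda(\cS\setminus\cT)$ commutes with $\pi$. We may therefore assume that $\Lambda$ is carried by $\cS\setminus\cT$, and we must show that a relatively harmonic cocycle $b$ is zero. Define random projections and random vectors by
\[
\Pi_n=q\,p_{\bar Z_1}\cdots p_{\bar Z_n},\qquad M_n=\Pi_nb(Z_n),
\]
so that $\Pi_0=q$ and $M_0=0$. By Lemma \ref{pair} we have $q\,q_{\bar Z_{n+1}}b(Z_{n+1})=0$. Hence $M_{n+1}=\Pi_nb(Z_{n+1})$, and
\[
M_{n+1}-M_n=\Pi_n\pi_{Z_n}b(X_{n+1}).
\]
For $n\ge1$ we have $\Pi_n\pi_{Z_n}=\Pi_n\pi_{Z_n}p$. As $p\,b(\mu)=0$, the sequence $(M_n)_{n\ge1}$ is a martingale. The increments, including the first one, are orthogonal in $L^2$, so
\[
\E\|M_n\|^2=\sum_s\mu(s)\sum_{k=0}^{n-1}\E\bigl\langle\pi_{Z_k}^{-1}\Pi_k\pi_{Z_k}b(s),b(s)\bigr\rangle .
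\]

We now reverse time. One has
\[
\pi_{Z_k}^{-1}\Pi_k\pi_{Z_k}=q_{\bar Z_k^{-1}}\prod_{j=1}^kp_{\bar Z_k^{-1}\bar Z_j}.
\]
By symmetry of $\mu$, the path $(\bar Z_k^{-1}\bar Z_{k-i})_{0\le i\le k}$ has the law of $(\bar Z_i)_{0\le i\le k}$. The projection above thus has the law of
\[
p_{\bar Z_0}\cdots p_{\bar Z_{k-1}}q_{\bar Z_k}=\Lambda\{S:\text{the first visit of $\bar Z$ to $S$ is at time }k\}.
\]
These sets are disjoint for different $k$. Summing over $k$ gives
\begin{equation}\label{L2}
\lim_{n\to\infty}\E\|M_n\|^2=\sum_s\mu(s)\int_{\cS}(1-h)\,d\langle\Lambda b(s),b(s)\rangle<\infty .
\end{equation}
So $M_n$ converges almost surely and in $L^2$ to a random vector $M_\infty$.

Let $\Pi_\infty$ be the decreasing limit of the $\Pi_n$. Since $\Pi_kM_n=M_n$ for $k\le n$, we have $\Pi_\infty M_\infty=M_\infty$. For a fixed $w\in\HH$, Fubini's theorem gives
\[
\E\|\Pi_\infty w\|^2=\int\esc\,d\langle\Lambda w,w\rangle=0,
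\]
because $\esc$ vanishes outside $\cT$. As $\HH$ is separable, $\Pi_\infty=0$ almost surely. Hence $M_\infty=0$ and the limit in \eqref{L2} is zero. Since $h<1$ on $\cS$, we get $b(s)=0$ for all $s\in\supp\mu$. Together with $b|_F=0$, this gives $b=0$.
\end{proof}

\begin{corollary}\label{vanish}
Assume that $\esc(S)=0$ for every support $S$. Let $\nu$ be any symmetric probability measure on $G$ with finite generating support. Then every $\nu$-harmonic cocycle vanishes on $N$. Consequently $\Hb(G,\pi)\simeq\Hb(G/N,\pi^N)$ for all $\pi$.
\end{corollary}

\begin{proof}
Here $\cT$ is empty. By Lemma \ref{rep} and Proposition \ref{key}, the reduced cohomology with values in $(\HH^N)^\perp$ is zero. So a $\nu$-harmonic cocycle takes its values in $\HH^N$, and its restriction to $N$ is a homomorphism to a vector space. This homomorphism is bounded on each $F^x$ by property (T), hence zero on each $F^x$, and so on $N$. The harmonic cocycles of $G$ and of $G/N$ are therefore the same.
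\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $\mu$ with generating support, and let $b$ be a harmonic cocycle. Let $K$ be the largest normal subgroup of $G$ contained in the subgroup $\{g\in L:b(g)=0\}$. Then $b$ is a harmonic cocycle of $G/K$.

Suppose $K\ne L$, and choose a non-trivial normal subgroup $F$ of $L/K$ with property (T). The walk on $Q$ returns to $e$ almost surely, so $\esc$ is identically zero. By Corollary \ref{vanish} applied to $G/K$, the cocycle $b$ vanishes on the normal closure of $F$. This contradicts the maximality of $K$.

Thus $b|_L=0$, and the harmonic cocycles of $G$ are exactly those inflated from $Q$. The last assertion follows since virtually abelian groups have $\HFD$ and abelian groups have $\HT$ \cite{Shalom}.
\end{proof}

\subsection{Non-Liouville groups with property $\HT$}\label{sec:B}

Let $G=B_d$, $L=A_d$ and $F=\{0,1\}\subset A_d$, and let $\mu$ be the step of simple random walk on $Q=\Z^{2d}$. We write $|\cdot|$ for the supremum norm on $Q$. For $z=(i_1,j_1,\dots,i_d,j_d)$, put
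\[
t^z=\prod_kt_k^{i_k}(1+t_k)^{j_k}.
\]
Then $F^z=\{0,t^z\}$ and $N=L$. Let $e_k,e_k'$ be the basis vectors corresponding to $t_k$ and $1+t_k$. A \emph{pattern} is a function $\omega:\Z^{2d}\to\mathbb F_2$ such that
\begin{equation}\label{three}
\omega(z)+\omega(z+e_k)+\omega(z+e_k')=0\qquad\text{for all }z\text{ and }k.
\end{equation}
For $d=1$, patterns form Ledrappier's subshift \cite{Ledrappier}. Its relation with $B_1$ is also used in \cite{BHM}.

If $S$ is a support containing $0$, then $1\notin K_S$. So some linear form $\lambda:A_d\to\mathbb F_2$ vanishes on $K_S$ and satisfies $\lambda(1)=1$. The function $\omega(z)=\lambda(t^z)$ is then a pattern with
\begin{equation}\label{inside}
\omega(0)=1,\qquad\supp\omega\subset S.
\end{equation}
Squaring the relation \eqref{three} in characteristic $2$ shows that it also holds with $2e_k,2e'_k$ in place of $e_k,e_k'$. Hence $z\mapsto\omega(a+2^\ell z)$ is a pattern whenever $\omega$ is, for all $a\in\Z^{2d}$ and $\ell\ge0$.

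\begin{lemma}\label{branch}
Let $\omega$ be a pattern with $\omega(0)=1$, and let $\ell\ge1$. Then $\supp\omega$ contains $3^{d\ell}$ points of norm less than $2^\ell$ which are pairwise incongruent modulo $2^\ell$.
\end{lemma}

\begin{proof}
First let $d=\ell=1$. Apply \eqref{three} to the three triangles containing $0$. It shows that $\supp\omega$ meets each of the pairs
\[
\{(1,0),(0,1)\},\qquad\{(-1,0),(-1,1)\},\qquad\{(0,-1),(1,-1)\}.
\]
These six points are non-zero modulo $2$, and no class modulo $2$ meets all three pairs. So $\supp\omega$ contains two incongruent points among them, in addition to $0$.

For $\ell=1$ and general $d$, apply this in the first coordinate plane, then in the second coordinate plane through each of the three points obtained, and so on. This gives $3^d$ points $a$. For $\ell>1$, apply the statement for $\ell-1$ to each of the patterns $z\mapsto\omega(a+2z)$, and take the resulting points $a+2z$.
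\end{proof}

\begin{proposition}\label{hit}
Let $2\le d\le4$, and let $\omega$ be a pattern with $\omega(0)=1$. From any starting point, simple random walk on $\Z^{2d}$ hits $\supp\omega$ almost surely.
\end{proposition}

\begin{proof}
We construct well spread probability measures on $\supp\omega$ and estimate their potentials, as in Frostman's method. For $d\le4$ we have $3^d>4^{d-1}$. We can therefore fix $\rho=2^\ell$ so large that
\[
\theta:=3^{d\ell}/4^d>\rho^{2d-2}.
\]
Given $n\ge1$, define random points $Y_n=0,Y_{n-1},\dots,Y_0$ with $\omega(\rho^jY_j)=1$ as follows. Once $Y_{j+1}$ is chosen, apply Lemma \ref{branch} to the pattern $z\mapsto\omega(\rho^{j+1}Y_{j+1}+\rho^jz)$. Pick $z$ uniformly among the $3^{d\ell}$ points it provides, and set $Y_j=\rho Y_{j+1}+z$.

Since $|z|<\rho$, a given value of $Y_j$ is compatible with at most $2^{2d}$ values of $Y_{j+1}$. By descending induction, $\PP(Y_j=y)\le\theta^{j-n}$ for all $y$. Also $|Y_0-\rho^jY_j|<\rho^j$. It follows that $|Y_0|<\rho^n$ and that
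\[
\PP(|Y_0-y|\le\rho^j)\le4^{2d}\theta^{j-n}\qquad(y\in\Z^{2d},\ 0\le j\le n).
\]

The Green function $\mathsf g(z)$ of $\Z^{2d}$ is comparable to $(1+|z|)^{2-2d}$, see \cite[Theorem 4.3.1]{LL}. Let $V(y)=\E\,\mathsf g(y-Y_0)$. With positive constants independent of $n$, we obtain
\[
\max V\le C\rho^{n(2-2d)}+C\sum_{j=0}^n\rho^{j(2-2d)}\theta^{j-n}\le C'\rho^{n(2-2d)},
\]
where we used $\theta\rho^{2-2d}>1$. On the other hand, $V(y)\ge c\rho^{n(2-2d)}$ when $|y|\le\rho^n$.

The function $V$ tends to zero at infinity and is harmonic outside a finite subset of $\supp\omega$. By optional stopping, the walk started at $y$ hits $\supp\omega$ with probability at least $V(y)/\max V$. As $n$ is arbitrary, this probability is at least $c/C'$ for \emph{every} $y$. So from each point there is a finite time within which $\supp\omega$ is hit with probability at least $c/(2C')$. Repeated use of the Markov property concludes.
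\end{proof}

\begin{proof}[Proof of Theorem \ref{baumslag} for $d\le4$]
The case $d=1$ is covered by Theorem \ref{main}. For $2\le d\le4$, Proposition \ref{hit} and \eqref{inside} show that $\esc(S)=0$ for every support. Corollary \ref{vanish} gives $\Hb(B_d,\pi)\simeq\Hb(\Z^{2d},\pi^{A_d})$, and $\Z^{2d}$ has $\HT$.
\end{proof}

\begin{remark}
We recall the entropy argument behind the failure of the Liouville property, compare \cite{Erschler,EF}. Let $\mathbf u_F$ be uniform on $F$, and consider the walk driven by $\mathbf u_F*\mu*\mathbf u_F$. Given its projection to $\Z^{2d}$, its $A_d$-coordinate at time $n\ge1$ is uniform in the span of $t^{\bar Z_0},\dots,t^{\bar Z_n}$. Elements $t^z$ with distinct $(i_1,\dots,i_d)$ have distinct lowest terms as Laurent series, so they are linearly independent. For $d\ge3$ these coordinates perform a transient walk, whose expected range grows linearly. The asymptotic entropy is thus positive, and the entropy criterion \cite{KV} applies.
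\end{remark}

\section{Groups without property $\HFD$}\label{sec:without}

From now on $G=L\rtimes Q$, $N=L$, and $\mu$ is supported on $Q$. We first observe that the cohomology left over by Proposition \ref{key} always obstructs $\HFD$.

\begin{lemma}\label{wm}
The representation of $Q$ on $\Lambda(\cT)\HH$ is weakly mixing. The group $G$ has $\HFD$ if and only if $Q$ has $\HFD$ and $\Hb(G,\pi)=0$ for every $\pi$ with $\HH^L=0$.
\end{lemma}

\begin{proof}
Let $(w_i)$ be an orthonormal basis of a finite dimensional $Q$-invariant subspace of $\Lambda(\cT)\HH$. Then $m=\sum_i\langle\Lambda w_i,w_i\rangle$ is a finite invariant measure on $\cT$. By \eqref{Ph},
\[
\int\esc\,dm=\int(Ph-h)\,dm=0.
\]
The translates of $\{\esc>0\}$ cover $\cT$, so $m=0$. This proves the first assertion.

If $G$ has $\HFD$, so does its quotient $Q$. Moreover, if $\HH^L=0$, then relatively harmonic cocycles take their values in the weakly mixing space $\Lambda(\cT)\HH$ by Proposition \ref{key}, and so they vanish.

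Conversely, split a weakly mixing representation as $\HH^L\oplus(\HH^L)^\perp$. As in Corollary \ref{vanish}, cocycles with values in $\HH^L$ vanish on $L$, so they are cocycles of $Q$. Under the two conditions, both summands have zero reduced cohomology.
\end{proof}

\subsection{Cocycles from measures of finite capacity}

\begin{proposition}\label{construct}
If some $\sigma$-finite $Q$-invariant measure $m$ on $\cS$ satisfies $0<\capa(m)<\infty$, then $G$ does not have $\HFD$.
\end{proposition}

The cocycle will be a virtual coboundary. It generalizes the one built from a voltage function in \cite[Proposition 4.1]{BZ}, where the supports involved are single points. We start with an energy estimate.

\begin{lemma}\label{energy}
Let $m$ be as in Proposition \ref{construct}. The function $\Gamma(S)=\sum_s\mu(s)\bigl(h(s^{-1}S)-h(S)\bigr)^2$ is $m$-integrable.
\end{lemma}

\begin{proof}
On $U$ we have $\Gamma=P(h^2)\le Ph=\esc$, which is integrable.

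To treat $U^c=\cS\setminus U$, let $\Phi(t)=t+(1-t)\log(1-t)$ on $[0,1)$. It satisfies $0\le\Phi(t)\le t$ and $\Phi''(t)=1/(1-t)$. Consider the killed operator $Tf=\one_{U^c}P(\one_{U^c}f)$, which is symmetric for $m$ and fixes $h$. Put $D=T\Phi(h)-\Phi(h)$, which vanishes on $U$.

Let $a$ be the least positive value of $\mu$. For $S\in U^c$ we have $Ph(S)=h(S)$, and hence $1-h(s^{-1}S)\le(1-h(S))/a$ for $s\in\supp\mu$. Expand $\Phi$ at $h(S)$ by Taylor's formula. The linear term averages to zero, and we get
\[
D\ge\frac{a\,\Gamma}{2(1-h)}\qquad\text{on }U^c.
\]
In particular $D\ge0$. Moreover $\sum_{k<n}T^kD\le T^n\Phi(h)\le T^nh=h$.

Let $r=\one_{U^c}P\one_U$. Decomposing according to the first visit to $S$ gives $\sum_{k\ge0}T^kr=\one_{U^c}(1-h)$. Therefore
\[
\frac a2\int_{U^c}\Gamma\,dm\le\int D\sum_kT^kr\,dm=\int r\sum_kT^kD\,dm\le\int rh\,dm=\int_UPh\,dm=\capa(m).\qedhere
\]
\end{proof}

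\begin{proof}[Proof of Proposition \ref{construct}]
Each $K_S$ is normal in $L$, and $xK_Sx^{-1}=K_{xS}$. Let
\[
\HH=\int_{\cS}^\oplus\ell^2(L/K_S)\,dm(S).
\]
The group $L$ acts by translations in each fibre, and $x\in Q$ maps the fibre over $S$ to the fibre over $xS$ by conjugation. This defines a unitary representation $\pi$ of $G$. The operators $\pi_g$ extend to all measurable sections, and so do the projections $p_x$, which act fibrewise.

Let $\xi_S$ be the Dirac mass at the identity of $L/K_S$, and let $v(S)=h(S)\xi_S$. If $h(S)\ne0$, then $e\notin S$ and $F\subset K_S$. So the section $v$ is $F$-invariant. For $x\in Q$ we have $\pi_xv(S)=h(x^{-1}S)\xi_S$. By Lemma \ref{energy}, $b=\partial v$ takes its values in $\HH$ on generators, hence everywhere. Thus $b\in Z^1_F$.

The operator $R=I-\partial\partial^*$ on $Z^1_F$ is a self-adjoint contraction, because $\|\partial w\|^2\le2\|w\|^2$. By the mean ergodic theorem, the Ces\`aro means of $R^nb$ converge to a cocycle $b'\in\ker\partial^*$, that is, to a relatively harmonic one. From \eqref{adjoint} we get $R^nb=\partial\bigl((p\pi_\mu)^nv\bigr)$ by induction. With $\Pi_n$ as in the proof of Proposition \ref{key}, this yields
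\[
q\,(R^nb)(\mu)=q(\pi_\mu p)^{n+1}v=\E\bigl[\Pi_{n+1}\pi_{Z_{n+1}}v\bigr].
\]

Fix $S\in U$. The number $\langle\Pi_{n+1}\xi_S,\xi_S\rangle$ is always non-negative. If $Z_1,\dots,Z_{n+1}$ avoid $S$, the groups $F^{Z_i}$ act trivially on the fibre over $S$, and this number equals
\[
\langle q\xi_S,\xi_S\rangle=1-[F:F\cap K_S]^{-1}\ge\tfrac12,
\]
since $S$ is a support. By the Markov property,
\[
\bigl\langle q\,(R^nb)(\mu)(S),\xi_S\bigr\rangle\ge\tfrac12\E\bigl[\one_{\{Z_1,\dots,Z_{n+1}\notin S\}}h(Z_{n+1}^{-1}S)\bigr]=\tfrac12\esc(S).
\]
This bound passes to $b'$ for $m$-almost every $S\in U$. As $\capa(m)>0$, we obtain $q\,b'(\mu)\ne0$. So the component of $b'$ in $(\HH^L)^\perp$ is a non-zero relatively harmonic cocycle, and Lemmas \ref{rep} and \ref{wm} conclude.
\end{proof}

\subsection{Wreath products}

Corollary \ref{wreath} follows from Theorem \ref{main}, Varopoulos' theorem, and the case $\Omega=Q$ of the next statement.

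\begin{proposition}
Let $H\ne\{e\}$ and $Q$ be finitely generated, and let $Q$ act transitively on an infinite set $\Omega$. The group $H\wr_\Omega Q=(\bigoplus_\Omega H)\rtimes Q$ has $\HFD$ if and only if $H$ has property (T), $Q$ has $\HFD$, and the Schreier graph of $\Omega$ is recurrent.
\end{proposition}

\begin{proof}
Fix $o\in\Omega$, with stabilizer $Q_o$, and identify $H$ with its copy at $o$.

Suppose that $H$ does not have property (T). By \cite{Shalom00}, it has a unitary representation on a space $\HH_0$ with non-zero reduced cohomology. So there is a non-zero cocycle $b_0$ which is harmonic for a symmetric measure $\nu$ with finite generating support in $H$. As in \cite[Appendix A]{BZ}, let $\bigoplus_\Omega H$ act coordinatewise on $\ell^2(\Omega,\HH_0)$, and let $Q$ permute the coordinates. Then $(f,x)\mapsto b_0\circ f$ is a non-zero $\frac12(\mu+\nu)$-harmonic cocycle. The representation is weakly mixing, since a non-zero finite dimensional invariant subspace would give a non-zero finite invariant measure on $\Omega$. So $\HFD$ fails.

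Now suppose that $H$ has property (T), and take $F=H$. The supports are the non-empty unions of cosets $xQ_o$, and the Schreier graph is recurrent exactly when $\esc(Q_o)=0$. In that case $\esc$ vanishes on $\cS$, and by Corollary \ref{vanish} the group has $\HFD$ if and only if $Q$ does. Otherwise, apply Proposition \ref{construct} to the counting measure on the set of cosets $xQ_o$, whose capacity is $\esc(Q_o)\in(0,1]$.
\end{proof}

\subsection{Baumslag groups $B_d$ with $d\ge5$}

\begin{proof}[Proof of Theorem \ref{baumslag} for $d\ge5$]
We keep the notation of Subsection \ref{sec:B}. Let $\lambda_1:A_1\to\mathbb F_2$ take the constant term of the Laurent expansion at $t=0$. Write $j=2^\ell j'+r$ with $0\le r<2^\ell$. Then
\[
(1+t)^j=(1+t)^r(1+t^{2^\ell})^{j'}.
\]
The polynomial $(1+t)^r$ has $2^{\sigma(r)}$ terms, where $\sigma(r)$ is the sum of the binary digits of $r$. So the pairs $(i,j)$ with $\lambda_1(t^i(1+t)^j)=1$ lie in at most $\sum_r2^{\sigma(r)}=3^\ell$ classes modulo $2^\ell$.

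Let $\lambda=\lambda_1^{\otimes d}$ on $A_d=A_1^{\otimes d}$, and let $S_0=\{z:\lambda(t^z)=1\}$. This set contains $0$, and it is a support because $K_{S_0}\subset\ker\lambda$. It belongs to
\[
\cS_0=\bigl\{S\in\cS:\ \#\bigl(S\cap(y+[0,2^\ell)^{2d})\bigr)\le3^{d\ell}\text{ for all }y\in\Z^{2d},\ \ell\ge0\bigr\}.
\]
The space $\cS_0$ is translation invariant and locally compact, and it is covered by the compact open sets $U_y=\{S\in\cS_0:y\in S\}$.

For $d\ge5$ we have $3^d<4^{d-1}$. The expected number of visits of the walk to any $S\in\cS_0$ is then at most $C\sum_\ell3^{d\ell}2^{\ell(2-2d)}<\infty$. Considering the last visit, we find $y\in S$ with $\esc(S-y)>0$. Thus $\cS_0\subset\cT$.

It remains to find an invariant measure. Let $C_r=[-r,r]^{2d}\cap\Z^{2d}$ and $\alpha(r)=\#(S_0\cap C_r)$. Since $\alpha$ grows at most polynomially, there are integers $r_n>n$ with $\alpha(r_n+n)/\alpha(r_n-n)\to1$. Put
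\[
m_n=\frac1{\alpha(r_n)}\sum_{z\in C_{r_n}}\delta_{S_0-z}.
\]
Then $m_n(U_y)\to1$ for every $y$. For $B\subset U_y$ and $n>|y|+|z|$, we have
\[
|m_n(B+z)-m_n(B)|\le\frac{\alpha(r_n+n)-\alpha(r_n-n)}{\alpha(r_n)}\longrightarrow0.
\]
So a subsequence of $(m_n)$ converges vaguely to an invariant Radon measure $m$ on $\cS_0$ with $m(U_0)=1$. Clearly $\capa(m)\le1$. Also $\capa(m)>0$, because the translates of $\{\esc>0\}$ cover $\cS_0$. Proposition \ref{construct} applies.
\end{proof}

\section{A criterion for semidirect products}\label{sec:criterion}

In view of Lemma \ref{wm} and Proposition \ref{construct}, Theorem \ref{criterion} reduces to the following converse.

\begin{proposition}\label{converse}
Assume that $Q$ has $\HFD$, and that $\Hb(G,\pi)\ne0$ for some $\pi$ with $\HH^L=0$. Then $\cS$ carries a $\sigma$-finite invariant measure $m$ with $0<\capa(m)<\infty$.
\end{proposition}

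Let $b\ne0$ be a relatively harmonic cocycle for such a $\pi$. By Proposition \ref{key} we may assume that $\Lambda$ is carried by $\cT$. Choose a probability measure $\kappa$ on $\cT$ with the same null sets as $\Lambda$; it is quasi-invariant. Write $\HH=\int^\oplus\HH_S\,d\kappa(S)$, so that $q_x$ is multiplication by $\one_{\{x\in S\}}$.

Let $W\supset\HH$ be the space of all measurable sections modulo null sets. For $x\in Q$, the covariance of $\Lambda$ implies that
\[
(\pi_xw)(S)=J_x(S)\,w(x^{-1}S),
\]
where $J_x(S):\HH_{x^{-1}S}\to\HH_S$ is a unitary multiplied by the square root of $dx_*\kappa/d\kappa$ at $S$. This formula extends the action of $Q$ to $W$. The $\sigma$-finite measures $m_w=\|w(\cdot)\|^2\kappa$, for $w\in W$, satisfy $m_{\pi_xw}=x_*m_w$.

We need the classical Hardy inequality attached to a positive superharmonic function, in the following form.

\begin{lemma}\label{hardy}
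For all $w\in\HH$, one has $\int\esc\,dm_w\le\frac12\sum_s\mu(s)\|\pi_sw-w\|^2$.
\end{lemma}

\begin{proof}
Let $u=1-h>0$. By \eqref{Ph}, and since $u=1$ on $U$, we have $Pu/u=1-\esc$. The arithmetic-geometric mean inequality in each fibre gives
\[
2|\langle\pi_sw,w\rangle|\le\int\frac{u(S)}{u(s^{-1}S)}\,dm_{\pi_sw}+\int\frac{u(s^{-1}S)}{u(S)}\,dm_w=\int\frac{u(sS)+u(s^{-1}S)}{u(S)}\,dm_w .
\]
Averaging over $s$, we get $\langle\pi_\mu w,w\rangle\le\|w\|^2-\int\esc\,dm_w$, which is the claim.
\end{proof}

\begin{proof}[Proof of Proposition \ref{converse}]
The argument is modelled on the Royden decomposition of a function of finite energy.

\emph{Step 1: $b$ is a virtual coboundary.} By Lemma \ref{pair}, we can define $v\in W$ by $v(S)=-b(x)(S)$ for any $x\in S$. Taking $x=e$ shows that $v=0$ on $U$. For $x,y\in Q$,
\[
q_{xy}\pi_xv=\pi_xq_yv=-q_{xy}\pi_xb(y)=q_{xy}\bigl(b(x)-b(xy)\bigr)=q_{xy}\bigl(b(x)+v\bigr).
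\]
As $y$ is arbitrary and supports are non-empty, $b=\partial v$ on $Q$.

\emph{Step 2: an invariant section.} By Lemma \ref{wm}, $\pi|_Q$ is weakly mixing. Since $Q$ has $\HFD$, there are $w_n\in\HH$ with $\partial w_n(x)\to b(x)$ for all $x\in Q$. By Lemma \ref{hardy}, the sequence $(w_n)$ is Cauchy in the $L^2$-norm of the measure $\esc\cdot\kappa$.

Pass to a subsequence along which $w_n$ converges almost everywhere on $\{\esc>0\}$, and $\partial w_n(x)\to b(x)$ almost everywhere for each $x$. Then $\pi_xw_n=w_n+\partial w_n(x)$ converges almost everywhere on $\{\esc>0\}$. Equivalently, $w_n$ converges almost everywhere on $x^{-1}\{\esc>0\}$. These sets cover $\cT$. So $w_n$ converges almost everywhere to a section $w\in W$, which satisfies $\partial w=b$ on $Q$ and $\int\esc\,dm_w<\infty$.

The section $w-v$ is $Q$-invariant, and hence so is the measure $m=m_{w-v}$. As $v=0$ on $U$, we have $\capa(m)=\int\esc\,dm_w<\infty$.

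\emph{Step 3: the capacity is positive.} Suppose $\capa(m)=0$. By invariance $m(\cT)=0$, so $w_n\to v$ almost everywhere. For two vectors $\xi,\eta$ of a Hilbert space, let $\Psi(\xi,\eta)$ be the point closest to $\xi$ in the closed ball of radius $\|\eta\|$ about $0$. The map $\Psi$ commutes with positive multiples of unitaries, and
\[
\|\Psi(\xi,\eta)-\Psi(\xi',\eta')\|\le\|\xi-\xi'\|+\|\eta-\eta'\|.
\]
Set $w_n'(S)=\Psi(v(S),w_n(S))$. This section lies in $\HH$ and vanishes on $U$, so $w'_n\in p\HH$. It converges to $v$ almost everywhere. For $s\in\supp\mu$ we have
\[
\|\partial w'_n(s)\|\le\|b(s)\|+\|\partial w_n(s)\|.
\]
Thus $\partial w'_n(s)$ is bounded in $\HH$ and converges to $b(s)$ almost everywhere, hence weakly. But $b$ is orthogonal to $\partial(p\HH)$ by \eqref{adjoint}. Therefore $\|b\|^2=\lim_n\langle\partial w_n',b\rangle=0$, a contradiction.
\end{proof}

\end{document}
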